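\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{coro}{Corollary}

\newcommand{\tk}{\mathbf{k}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Ll}{\mathfrak{l}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Lp}{\mathfrak{p}}
\newcommand{\Lb}{\mathfrak{b}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\Lq}{\mathfrak{q}}
\newcommand{\Li}{\mathfrak{i}}
\newcommand{\Lo}{\mathfrak{o}}
\newcommand{\Lsp}{\mathfrak{sp}}
\newcommand{\Lgl}{\mathfrak{gl}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KW}{(\mathbf{KW})}

\begin{document}
\title[The Kac--Weisfeiler conjecture in bad characteristic]
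{The Kac--Weisfeiler conjecture for nilpotent characters and for classical
Lie algebras in bad characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kac--Weisfeiler divisibility, with exponent half the codimension
of the Lie algebra stabilizer, for all nilpotent $p$-characters of all
reductive groups in every characteristic. For the symplectic and orthogonal
Lie algebras in characteristic 2 we prove it for arbitrary $p$-characters.
The tools are a degeneration of the reduced enveloping algebra and a
restriction formula for dimensions, modelled on the one used to compute the
Springer correspondence.
\end{abstract}
\maketitle

\section{Introduction}

Fix an algebraically closed field $\tk$ of characteristic $p>0$ and a connected
reductive group $G$ over $\tk$ with Lie algebra $\Lg$. Every simple
$\Lg$-module has a $p$-character $\chi\in\Lg^*$. Kac and Weisfeiler \cite{KW}
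conjectured that its dimension is divisible by $p^{(\dim G.\chi)/2}$. Premet
\cite{P1} proved this for good $p$, under mild further conditions on $G$. Other
proofs were given by Premet and Skryabin \cite{PS} and, for $p$ larger than the
Coxeter number, by Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR}. Under these
hypotheses $\dim G.\chi$ equals the codimension of the stabilizer $\Lg_\chi$ of
$\chi$ in $\Lg$. For bad $p$ the two numbers may differ, and the statement with
$\dim G.\chi$ is false (see \ref{ss-orbit}). The question is then whether the
dimension is divisible by
$$p^{(\dim\Lg-\dim\Lg_\chi)/2}.$$
The proofs in \cite{P1,PS} use a nilpotent subalgebra constructed from a good
grading of $\Lg$, and this construction breaks down for bad $p$. As far as we
know, the question has remained open in general, even for nilpotent $\chi$.

We answer it affirmatively for every nilpotent $\chi$, with no condition on $G$
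or $p$. For the symplectic and orthogonal Lie algebras, whose only bad prime is
2, we answer it for every $\chi$. The second result does not follow from the
first by the usual reduction \cite{KW,FP}, because for bad $p$ the stabilizer
of a semisimple element need not be a Levi subalgebra. For the exceptional
groups and for the other isogeny forms of the classical groups, some
non-nilpotent $\chi$ remain untreated; see \ref{ss-left}.

Our treatment of non-nilpotent characters follows the method by which Xue
\cite{X2}, after Lusztig \cite{Lu}, computes the Springer correspondence for
classical Lie algebras and their duals in characteristic 2. There $\Lg$ is
compared with a Levi subalgebra $\Ll$ through the part of a coadjoint orbit
lying over a given point of $\Ll^*$. The comparison is made explicit by viewing
elements of $\Lg^*$ as forms on the natural module. We show that the same part
of the orbit controls the dimensions of $\Lg$-modules. The nilpotent case, from
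which the comparison starts, is proved by degenerating the reduced enveloping
algebra to a matrix algebra over a commutative ring.

\section{Recollections and outline}

\subsection{}\label{ss-not}
Let $\Lg$ be any finite dimensional restricted Lie algebra over $\tk$, and let
$\chi\in\Lg^*$. The reduced enveloping algebra $U_\chi(\Lg)$ is the quotient of
$U(\Lg)$ by the central elements $x^p-x^{[p]}-\chi(x)^p$, $x\in\Lg$. The
ordered monomials in a basis of $\Lg$ with exponents less than $p$ form a basis
of $U_\chi(\Lg)$.

Let $\Lg_\chi$ be the radical of the alternating form
$B_\chi(x,y)=\chi([x,y])$, and set
$$r(\chi)=\tfrac12(\dim\Lg-\dim\Lg_\chi).$$
Let $\delta(\chi)$ be the greatest common divisor of the dimensions of the
simple $U_\chi(\Lg)$-modules. It divides the dimension of every finite
dimensional $U_\chi(\Lg)$-module. We study the property
$$\KW\qquad\qquad p^{r(\chi)}\ \text{ divides }\ \delta(\chi).$$

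\subsection{}\label{ss-twist}
The numbers $r(\chi)$ and $\delta(\chi)$ are invariant under automorphisms of
the restricted Lie algebra $\Lg$. They also have the following invariance.

\begin{lem}
Let $\Li$ be a restricted ideal of $\Lg$ with $\Lg/\Li$ abelian, and let
$\eta\in\Lg^*$ vanish on $\Li$. Then $\eta$ is the $p$-character of a one
dimensional module. For all $\chi$ we have $r(\chi+\eta)=r(\chi)$ and
$\delta(\chi+\eta)=\delta(\chi)$.
\end{lem}
\begin{proof}
The algebra $U_\eta(\Lg/\Li)$ is nonzero, commutative and finite dimensional,
so it has a one dimensional module. Tensoring with this module is a dimension
preserving equivalence from $U_\chi(\Lg)$-modules to
$U_{\chi+\eta}(\Lg)$-modules. Finally $B_{\chi+\eta}=B_\chi$.
\end{proof}

\subsection{}\label{ss-red}
Now let $\Lg$ be the Lie algebra of a connected reductive group $G$, which acts
on $\Lg^*$ by $(g.\chi)(x)=\chi(\Ad(g^{-1})x)$. Fix a maximal torus $T$ in a
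Borel subgroup $B$, with $\Lb=\operatorname{Lie}B$. Choose root vectors
$e_\alpha$ such that $[e_\alpha,e_{-\alpha}]=h_\alpha=d\alpha^\vee(1)$.

For a parabolic subgroup $P=LU_P$ with Levi subgroup $L\supset T$, write
$\Lg=\Ln_P^-\oplus\Ll\oplus\Ln_P$ and $\Lp=\Ll\oplus\Ln_P$. As in \cite{X2}, put
$$\Ln_P^*=\{\xi\in\Lg^*\mid\xi(\Lp)=0\}.$$
Restriction identifies this space with the dual of $\Ln_P^-$.

An element of $\Lg^*$ is \emph{nilpotent} if it vanishes on the Lie algebra of
some Borel subgroup. We use the following known theorem.
\begin{equation}\label{e-fin}
\text{For any $G$ and $p$, the number of nilpotent $G$-orbits in $\Lg^*$ is finite.}
\end{equation}
For bad $p$ it rests on \cite{He,HS,X1} and was completed in \cite{X3}.

\subsection{}\label{ss-levitype}
We say that $\chi$ is of \emph{Levi type} if it is $G$-conjugate to a sum
$\chi_s+\chi_n$ such that, for some $P=LU_P\supset B$:
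\begin{enumerate}
\item[(l1)] $\chi_s$ vanishes on all root spaces, and $\chi_s(h_\alpha)=0$ if
and only if $\alpha$ is a root of $L$;
\item[(l2)] $\chi_n$ vanishes on $\Lb$ and on $\Ln_P^-$.
\end{enumerate}
Nilpotent elements are of Levi type, with $L=G$. For $G=GL(n)$ every $\chi$ is
of Levi type, as one sees by writing $\chi=\tr(Y\,\cdot)$ with $Y$ in Jordan
normal form.

\subsection{}\label{ss-class}
Assume $p=2$. Let $V$ be a vector space of dimension $N$ with an alternating
form $\beta$ whose radical has dimension at most 1. For $v,w\in V$ define
endomorphisms
$$v\wedge w:\ u\mapsto\beta(v,u)w+\beta(w,u)v,\qquad
v^{(2)}:\ u\mapsto\beta(v,u)v.$$
The first formula embeds $\Lambda^2V$ in $\Lgl(V)$. Denote the image by
$\Lo(V)$ or $\Lo(N)$.

Let $Q$ be any nondegenerate quadratic form with polarization $\beta$. The Lie
algebra of $SO(V,Q)$ consists of the $x$ with $\tr x=0$ and $\beta(xv,v)=0$ for
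all $v$. It contains $\Lo(V)$ and has dimension $\binom N2$, so it equals
$\Lo(V)$. In particular it does not depend on $Q$. This is the familiar source
of extra automorphisms in characteristic 2; see \cite{Ho}.

If $N=2n$, then $\Lsp(V)=\Lsp(2n)$ is the space of $x$ for which $\beta(xv,w)$
is symmetric, and $\Lo(V)$ is the subspace for which it is alternating. For
$x,y\in\Lsp(V)$ we have $\beta([x,y]v,v)=0$ and $\beta(x^2v,v)=0$. Hence
$\Lo(V)$ is a restricted ideal of $\Lsp(V)$ with abelian quotient. The
$v^{(2)}$, for $v$ in a basis of $V$, map to a basis of this quotient.

\subsection{}\label{ss-main}
Our results are the following.

\begin{thmA}
Let $G$ be any connected reductive group and $p$ any prime. Then $\KW$ holds
for every nilpotent $\chi\in\Lg^*$, and more generally for every $\chi$ of Levi
type.
\end{thmA}

\begin{thmB}
Let $p=2$ and let $\Lg$ be $\Lsp(2n)$ or $\Lo(N)$. Then $\KW$ holds for every
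$\chi\in\Lg^*$.
\end{thmB}

\begin{thmC}
Let $\Lg$ be any finite dimensional restricted Lie algebra and let
$\chi\in\Lg^*$. Then $\KW$ holds for $t\chi$ for all but finitely many
$t\in\tk$.
\end{thmC}

\subsection{}\label{ss-R}
Let $P=LU_P$ be as in \ref{ss-red}. Assume that $\chi(\Ln_P)=0$, and put
$\chi'=\chi|_\Ll$. The numbers $r(\chi')$ and $\delta(\chi')$ refer to $\Ll$.
We have $U_P.\chi\subset\chi+\Ln_P^*$.

Suppose that $F\subset\chi+\Ln_P^*$ is an affine subspace of dimension $e$, and
that there is a morphism $\sigma:F\to U_P$ with $\sigma(\xi).\chi=\xi$ for all
$\xi\in F$. To each nonzero finite dimensional $U_\chi(\Lg)$-module $M$ we
attach finite dimensional $U_{\chi'}(\Ll)$-modules $N_0,N_1,\ldots$ satisfying
the restriction formula
$$(\mathbf R)\qquad\qquad
\dim M=p^e\sum_{a=0}^e(-1)^{e-a}\binom ea\dim N_{j+a}\qquad(j\gg0).$$
In particular, $p^e\delta(\chi')$ divides $\delta(\chi)$.

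\subsection{}
Formula $(\mathbf R)$ is proved in section \ref{sec-R}, and Theorems C and A in
section \ref{sec-nil}. Theorem B is proved for $\Lsp(2n)$ and $\Lo(2n)$ in
section \ref{sec-even}, and for $\Lo(2n+1)$ in section \ref{sec-odd}. Apart
from standard facts, the only result we quote is \eqref{e-fin}.

\section{Restriction formula}\label{sec-R}

We keep the notation of \ref{ss-R} and put $d=\dim M$. The idea is to spread
$M$ out over $F$ and compute the Bernstein degree of the resulting module.
Dimensions of modular representations have been related to growth invariants
before, notably in \cite{BMR,BL} for large $p$.

\subsection{}\label{ss-fam}
For $x\in\Lg$ let $x_F\in\tk[F]$ be the affine function $\xi\mapsto\xi(x)$. Let
$R=\{f^p\mid f\in\tk[F]\}$, a polynomial ring in $e$ variables.

\begin{lem}
There is a finitely generated projective $R$-module $N$ of rank $d$, with an
$R$-linear action of $\Lg$, on which $x^p-x^{[p]}$ acts as $x_F^p$ for all
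$x\in\Lg$.
\end{lem}
\begin{proof}
Put $H=U_P$ and let $H_1$ be its Frobenius kernel. Since $\chi(\Ln_P)=0$, the
module $M$ is restricted for $\Ln_P$, so it is an $H_1$-module. The action map
$\Lg\otimes M\to M$ is $\Ln_P$-equivariant, hence $H_1$-equivariant.

Let $H_1$ act on $\tk[H]$ by right translation and set
$$\mathcal M=(\tk[H]\otimes M)^{H_1}.$$
The map $H\to H/H_1$ is an $H_1$-torsor, and $\tk[H]^{H_1}$ is the ring
$\tk[H]^p$ of $p$-th powers. By faithfully flat descent, $\mathcal M$ is a
finitely generated projective $\tk[H]^p$-module of rank $d$.

For $x\in\Lg$, the function $u\mapsto\Ad(u^{-1})x$ is an $H$-invariant element
of $\tk[H]\otimes\Lg$. It therefore acts on $\tk[H]\otimes M$ and preserves
$\mathcal M$. Evaluation at the points of $H$ shows that this defines an action
of $\Lg$, and that $x^p-x^{[p]}$ acts as the function
$u\mapsto(u.\chi)(x)^p$.

Let $N$ be obtained from $\mathcal M$ by extension of scalars along
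$\sigma^*:\tk[H]^p\to R$. Since $\sigma(\xi).\chi=\xi$, the function above
pulls back to $x_F^p$.
\end{proof}

\subsection{}
We prove $(\mathbf R)$. For $x\in\Ll$ the function $x_F$ is the constant
$\chi'(x)$, so $N$ is a $U_{\chi'}(\Ll)$-module. As $U_{\chi'}(\Ll)$ is finite
dimensional, we can choose a finite dimensional $\Ll$-stable subspace $N_0$
which generates $N$ over $R$. Let $U_j$ be the $j$-th term of the standard
filtration of $U(\Ln_P^-)$, and put
$$N_j=U_jN_0.$$
Since $\Ll$ normalizes $\Ln_P^-$, each $N_j$ is a finite dimensional
$U_{\chi'}(\Ll)$-module. The graded module $\bigoplus N_j/N_{j-1}$ is finitely
generated over the symmetric algebra $S(\Ln_P^-)$. Hence there is a polynomial
$h$ with $\dim N_j=h(j)$ for large $j$.

Let $y_1,\ldots,y_m$ be a basis of $\Ln_P^-$ and put
$\zeta_a=y_a^p-y_a^{[p]}$. The space $U_j$ has a basis consisting of the
products
$$\zeta_1^{\mu_1}\cdots\zeta_m^{\mu_m}\,y_1^{\nu_1}\cdots y_m^{\nu_m},
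\qquad 0\leq\nu_a<p,\qquad p\textstyle\sum\mu_a+\sum\nu_a\leq j.$$
Let $R_i\subset R$ be the space of $p$-th powers of polynomials of degree at
most $i$ on $F$. Its dimension is $\binom{i+e}{e}$. Because
$F\subset\chi+\Ln_P^*$, the functions $(y_a)_F$ together with the constants
span all affine functions on $F$. So the polynomials of degree at most $i$ in
the $\zeta_a$ act on $N$ through exactly the elements of $R_i$. It follows that
\begin{equation}\label{e-sand}
R_iN_0\subset N_{pi}\subset R_iN_{m(p-1)}.
\end{equation}

Let $E$ be any finite dimensional subspace generating $N$ over $R$. Then $E$
contains $d$ elements which are linearly independent over $R$. Also $N$ embeds
in $R^d$, and the image of $E$ lies in $(R_c)^d$ for some $c$. Therefore
$$d\binom{i+e}{e}\leq\dim R_iE\leq d\binom{i+c+e}{e}.$$
Applying this to both ends of \eqref{e-sand}, we find that
$h(pi)\sim d\,i^e/e!$ as $i\to\infty$. Thus $h$ has degree $e$ and leading
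coefficient $d/(p^e\,e!)$. Its $e$-th finite difference is the constant
$d/p^e$, which is $(\mathbf R)$.\qed

\subsection{}\label{ss-levi}
We apply $(\mathbf R)$ in two situations. Let $\gamma$ be a cocharacter of $T$
with centralizer $L$ and with positive weights on $\Ln_P$.

\begin{prop}
Assume that $\chi$ vanishes on $\Ln_P\oplus\Ln_P^-$, and that one of the
following holds:
\begin{enumerate}
\item[(a)] $B_\chi$ restricts to a perfect pairing $\Ln_P\times\Ln_P^-\to\tk$;
\item[(b)] $\gamma$ has only one weight on $\Ln_P$.
\end{enumerate}
If $\KW$ holds for $(\Ll,\chi')$, then it holds for $(\Lg,\chi)$.
\end{prop}
\begin{proof}
With respect to $B_\chi$, the subspaces $\Ln_P$ and $\Ln_P^-$ are isotropic and
orthogonal to $\Ll$. Hence
$$r(\chi)=r(\chi')+e,$$
where $e$ is the rank of the pairing $\Ln_P\times\Ln_P^-\to\tk$. By
$(\mathbf R)$, it suffices to find $F$ and $\sigma$ with $\dim F=e$.

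Writing $U_P$ as a product of root subgroups, we identify it $T$-equivariantly
with the vector space $\Ln_P$. Since $\gamma$ fixes $\chi$, the map
$$\phi:U_P\to\Ln_P^*,\qquad u\mapsto u.\chi-\chi,$$
commutes with $\gamma$. Both sides have the same positive weights. The
differential of $\phi$ at $1$ is $x\mapsto-B_\chi(x,\cdot)$, which has rank
$e$.

In case (a), $\phi^*$ is a homomorphism of positively graded polynomial rings
which is bijective on indecomposable elements. It is therefore surjective, and
hence bijective, since the two rings have the same Krull dimension. Take
$F=\chi+\Ln_P^*$ and $\sigma(\xi)=\phi^{-1}(\xi-\chi)$.

In case (b), equivariance forces $\phi$ to be homogeneous of degree one, that
is, linear. Take $F=\chi+\operatorname{Im}\phi$, and define $\sigma$ by a
linear section of $\phi$.
\end{proof}

In case (a) the conclusion also follows from the classical Morita equivalence
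of \cite{KW,FP}. Case (b) allows the pairing to be degenerate, which is what we
need in characteristic 2.

\section{Nilpotent characters}\label{sec-nil}

\subsection{}\label{ss-deg}
In this subsection and the next, $\Lg$ is an arbitrary restricted Lie algebra
with basis $x_1,\ldots,x_m$, and $\chi\in\Lg^*$.

Premet and Skryabin \cite{PS} degenerate $U_\chi(\Lg)$ to a commutative algebra
and then use semicontinuity. We argue in the same spirit, but centre the
generators at $\chi$ and rescale them by the square root of their parameter, so
that $B_\chi$ survives in the limit. This scaling is suggested by the Kazhdan
filtration and by the decomposition theorem of Losev \cite{Lo}. Splitting off a
Weyl algebra to obtain divisibility for large $p$ appears in the work of
Tikaradze \cite{Ti}.

\begin{prop}
There is a $\tk[s]$-algebra $A$, free of rank $p^m$, whose fibres
$A_c=A/(s-c)A$ have the following properties.

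$\mathrm{(i)}$ For $c\neq0$ we have $A_c\cong U_{c^{-2}\chi}(\Lg)$.

$\mathrm{(ii)}$ There is a unital homomorphism
$\Mat_{p^{r(\chi)}}(\tk)\to A_0$.
\end{prop}
\begin{proof}
Let $\tilde A$ be the quotient of $U(\Lg)\otimes\tk[s,s^{-1}]$ by the elements
$x^p-x^{[p]}-s^{-2p}\chi(x)^p$. For $x\in\Lg$ put
$$z(x)=sx-s^{-1}\chi(x)\in\tilde A.$$
This is linear in $x$. We have $[z(x),z(y)]=s^2[x,y]$ and
$z(x)^p=s^px^p-s^{-p}\chi(x)^p=s^px^{[p]}$. In terms of $z$ these identities
read
\begin{align}
[z(x),z(y)]&=s\,z([x,y])+\chi([x,y]),\label{e-1}\\
z(x)^p&=s^{p-1}z(x^{[p]})+s^{p-2}\chi(x^{[p]}).\label{e-2}
\end{align}
No negative power of $s$ occurs on the right, even for $p=2$.

By the Poincar\'e--Birkhoff--Witt theorem, the monomials
$z(x_1)^{\nu_1}\cdots z(x_m)^{\nu_m}$ with $0\leq\nu_i<p$ form a basis of
$\tilde A$ over $\tk[s,s^{-1}]$. Let $A$ be their $\tk[s]$-span. By
\eqref{e-1}, \eqref{e-2} and induction on the number of factors, every product
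of the $z(x_i)$ lies in $A$. So $A$ is a subalgebra. As $A[s^{-1}]=\tilde A$,
we get (i).

In $A_0$ we have $[z(x),z(y)]=B_\chi(x,y)$ and $z(x)^p\in\tk$. Put $r=r(\chi)$.
Choose $u_1,v_1,\ldots,u_r,v_r\in\Lg$ with $B_\chi(u_i,v_j)=\delta_{ij}$ and
$B_\chi(u_i,u_j)=B_\chi(v_i,v_j)=0$. Subtracting suitable scalars from $z(u_i)$
and $z(v_i)$, we obtain $a_i,b_i\in A_0$ with
$$[a_i,b_j]=\delta_{ij},\qquad[a_i,a_j]=[b_i,b_j]=0,\qquad a_i^p=b_i^p=0.$$
These are defining relations of the algebra of all endomorphisms of
$\tk[X_1,\ldots,X_r]/(X_1^p,\ldots,X_r^p)$, with $a_i=\partial/\partial X_i$
and $b_i=X_i$. This gives (ii).
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem C]
Let $d\leq p^m$ be a positive integer not divisible by $p^{r(\chi)}$. Using a
basis of $A$, identify every $A_c$ with $\tk^{p^m}$. The pairs $(c,I)$ such
that $I$ is a left ideal of codimension $d$ in $A_c$ form a closed subset of
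the product of $\mathbb A^1$ with a Grassmannian. Its image $Z_d$ in
$\mathbb A^1$ is closed, since the Grassmannian is complete. By Proposition
\ref{ss-deg} (ii), $A_0$ has no module of dimension $d$. Hence $0\notin Z_d$,
and $Z_d$ is finite.

Every simple $A_c$-module is the quotient of $A_c$ by a left ideal. So for
$c\neq0$ outside the finite union of the $Z_d$, the number $p^{r(\chi)}$
divides $\delta(c^{-2}\chi)$. Every $t\neq0$ has the form $c^{-2}$, and
$r(t\chi)=r(\chi)$ for such $t$. The theorem follows.
\end{proof}

\begin{coro}
If $t\chi$ is conjugate to $\chi$ under the automorphism group of the
restricted Lie algebra $\Lg$ for infinitely many $t\in\tk$, then $\KW$ holds
for $\chi$.
\end{coro}

\subsection{}
\begin{proof}[Proof of Theorem A]
First let $\chi$ be nilpotent. All $t\chi$ with $t\in\tk^*$ are nilpotent, so
by \eqref{e-fin} they lie in finitely many orbits. Thus for some $t_0\neq0$ we
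have $t\chi\in G.(t_0\chi)$ for infinitely many $t$. For these $t$ we get
$(t/t_0)\chi\in G.\chi$, and the corollary applies.

Now let $\chi=\chi_s+\chi_n$ be as in \ref{ss-levitype}. The $e_\alpha$ and
$h_\alpha$, for $\alpha$ a root of $L$, span a restricted ideal of $\Ll$ with
abelian quotient, and $\chi_s$ vanishes on it. The form $\chi_n|_\Ll$ is
nilpotent. By the first part of the proof and Lemma \ref{ss-twist}, $\KW$ holds
for $(\Ll,\chi|_\Ll)$.

The form $\chi$ vanishes on $\Ln_P\oplus\Ln_P^-$. Let $\alpha,\alpha'$ be roots
of $\Ln_P$. We have $\chi([e_\alpha,e_{-\alpha}])=\chi_s(h_\alpha)\neq0$. If
$\alpha\neq\alpha'$, then $\chi([e_\alpha,e_{-\alpha'}])$ vanishes unless
$\alpha-\alpha'$ is a negative root. So when the roots are ordered by height,
the pairing $\Ln_P\times\Ln_P^-\to\tk$ has an invertible triangular matrix.
Proposition \ref{ss-levi} (a) completes the proof.
\end{proof}

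In particular, $\KW$ holds for every $\chi$ when $\Lg=\Lgl(n)$.

\section{Symplectic and even orthogonal Lie algebras}\label{sec-even}

In this section $p=2$, $\dim V=2n$, and $\Lg$ is $\Lsp(V)$ or $\Lo(V)$.

\subsection{}\label{ss-lag}
Let $\chi\in\Lg^*$. The form $(v,w)\mapsto\chi(v\wedge w)$ is alternating, so
there is a unique $X\in\Lo(V)$ with
$$\chi(v\wedge w)=\beta(Xv,w)\qquad(v,w\in V).$$
For nilpotent $\chi\in\Lsp(V)^*$, this is the endomorphism denoted $T_\chi$ in
\cite{X2}. The next lemma is part of the classical theory of pairs of
alternating forms. We include its proof.

\begin{lem}
There is a decomposition $V=E\oplus E'$ into $X$-stable totally isotropic
subspaces.
\end{lem}
\begin{proof}
The operator $X$ is self-adjoint, so its generalized eigenspaces are mutually
orthogonal. We may thus assume that $X$ has a single eigenvalue. The identity
lies in $\Lo(V)$, so we may also assume that $X^m=0$ and $X^{m-1}\neq0$ for
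some $m\geq1$.

For all $v$ and $j$ we have
$$\beta(X^{2j}v,v)=\beta(X^jv,X^jv)=0,\qquad
\beta(X^{2j+1}v,v)=\beta(X(X^jv),X^jv)=0.$$
Hence every cyclic subspace $\tk[X]v$ is totally isotropic.

Choose $v,w$ with $\beta(X^{m-1}v,w)\neq0$. The matrix with entries
$\beta(X^iv,X^jw)$, $0\leq i,j<m$, has zero entries for $i+j\geq m$ and nonzero
entries for $i+j=m-1$. It is therefore invertible. So
$\tk[X]v\oplus\tk[X]w$ is a nondegenerate $X$-stable subspace with a
decomposition of the required kind. Its orthogonal complement is $X$-stable,
and we conclude by induction on $\dim V$.
\end{proof}

\subsection{}\label{ss-even}
We prove Theorem B for $\Lo(2n)$. Choose $E,E'$ as in Lemma \ref{ss-lag}, and
define a quadratic form by
$$Q(v+v')=\beta(v,v')\qquad(v\in E,\ v'\in E').$$
It has polarization $\beta$. By \ref{ss-class}, $\Lg$ is the Lie algebra of
$G=SO(V,Q)$. Note that the group $G$ has been chosen to suit $\chi$. This is
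allowed because $\KW$ involves only $\Lg$ and $\chi$.

Let $\gamma$ be the cocharacter of $G$ acting by $t$ on $E$ and by $t^{-1}$ on
$E'$. It defines a parabolic subgroup $P$ with Levi subgroup $L=GL(E)$, and
$$\Ln_P=E\wedge E,\qquad\Ln_P^-=E'\wedge E'.$$
The only weight of $\gamma$ on $\Ln_P$ is 2. Since $E$ and $E'$ are $X$-stable
and totally isotropic, $\chi$ vanishes on $\Ln_P\oplus\Ln_P^-$. By Theorem A,
$\KW$ holds for $\chi|_\Ll$, as $\Ll=\Lgl(E)$. By Proposition \ref{ss-levi}
(b), it holds for $\chi$.

\subsection{}
We prove Theorem B for $\Lsp(2n)$. Take $G=Sp(V)$, and define $E,E',\gamma,P,L$
as above. Choose bases $v_1,\ldots,v_n$ of $E$ and $v_1',\ldots,v_n'$ of $E'$.
Then $\Ln_P$ is spanned by $E\wedge E$ and the $v_i^{(2)}$, while $\Ln_P^-$ is
spanned by $E'\wedge E'$ and the $(v_i')^{(2)}$.

By \ref{ss-class}, there is $\eta\in\Lg^*$ which vanishes on $\Lo(V)$ and
agrees with $\chi$ on all $v_i^{(2)}$ and $(v_i')^{(2)}$. By Lemma
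\ref{ss-twist}, we may replace $\chi$ by $\chi-\eta$. This does not change $X$,
and now $\chi$ vanishes on $\Ln_P\oplus\Ln_P^-$. Again $\Ll=\Lgl(E)$, and 2 is
the only weight of $\gamma$ on $\Ln_P$. Theorem A and Proposition \ref{ss-levi}
(b) give $\KW$ for $\chi$.

\section{Odd orthogonal Lie algebras}\label{sec-odd}

In this section $p=2$, $\dim V=2n+1$ and $\Lg=\Lo(V)$. We prove Theorem B by
induction on $n$. The case $n=0$ is trivial.

\subsection{}\label{ss-q}
Write $V=\tk v_0\oplus V'$, where $v_0$ spans the radical of $\beta$. For
$w\in V'$ put $a_w=v_0\wedge w$, and let $\La$ be the space of all $a_w$. Then
$\Lg=\Lo(V')\oplus\La$, and
$$a_wa_{w'}=0\ \text{ in }\End(V),\qquad[x,a_w]=a_{xw}\quad(x\in\Lo(V')).$$
So $\La$ is an abelian ideal on which the $p$-th power map is zero.

Let $\chi\in\Lg^*$. Define $v_1\in V'$ by $\chi(a_w)=\beta(v_1,w)$. Then
$\chi([x,a_w])=\beta(xv_1,w)$ for $x\in\Lo(V')$. Hence the orthogonal
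complement of $\La$ for $B_\chi$ is the restricted subalgebra
$$\Lq=\Lq'\oplus\La,\qquad\Lq'=\{x\in\Lo(V')\mid xv_1=0\}.$$

If $v_1=0$, then $\Lq'=\Lo(2n)$. If $v_1\neq0$, let $W$ be the orthogonal
complement of $v_1$ in $V'$. It has dimension $2n-1$ and radical $\tk v_1$. The
map $x\mapsto xv_1$ is contraction with $\beta(\cdot,v_1)$, so
$\Lq'=\Lambda^2W$. Restriction to $W$ is then an isomorphism of restricted Lie
algebras $\Lq'\cong\Lo(2n-1)$. In both cases $\KW$ holds for
$(\Lq',\chi|_{\Lq'})$, by \ref{ss-even} or by the induction hypothesis.

\subsection{}
Put $c=\dim\Lg-\dim\Lq$. By \ref{ss-q}, the following lemma completes the proof
of Theorem B. Its second part is a case of the standard theory of induction
from the stabilizer of a character of an ideal \cite[Chapter 5]{SF}.

\begin{lem}
$\mathrm{(i)}$ We have $r(\chi)=c+r(\chi|_{\Lq'})$.

$\mathrm{(ii)}$ For every simple $U_\chi(\Lg)$-module $M$ there is a
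$U_\chi(\Lq')$-module $M'$ with $\dim M=2^c\dim M'$.
\end{lem}
\begin{proof}
(i) The image of $\La$ in the symplectic space $\Lg/\Lg_\chi$ is isotropic of
dimension $c$, and its orthogonal complement is the image of $\Lq$. So $B_\chi$
has rank $2r(\chi)-2c$ on $\Lq$. As $\La$ lies in the radical of
$B_\chi|_\Lq$, the rank on $\Lq'$ is the same.

(ii) The operators $a-\chi(a)$, $a\in\La$, commute and have square zero on $M$.
Their common kernel $M'$ is therefore nonzero. It is $\Lq$-stable, since
$\chi([\Lq,\La])=0$. Put
$$\tilde M=U_\chi(\Lg)\otimes_{U_\chi(\Lq)}M'.$$
This module has dimension $2^c\dim M'$ and maps onto $M$.

Choose a basis $x_1,\ldots,x_c$ of a complement to $\Lq$, and elements
$a_1,\ldots,a_c\in\La$ with $\chi([a_i,x_j])=\delta_{ij}$. For
$I\subset\{1,\ldots,c\}$ let $x_I$ be the ordered product of the $x_i$ with
$i\in I$. Then $\tilde M=\bigoplus_Ix_I\otimes M'$, and we filter it by $|I|$.

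Since $\La$ is an ideal, induction on $|I|$ shows that each $a-\chi(a)$ lowers
the filtration by one. Moreover, modulo terms of degree less than $|I|-1$, the
element $(a_i-\chi(a_i))(x_I\otimes m)$ equals $x_{I\setminus\{i\}}\otimes m$
if $i\in I$, and zero otherwise. It follows that every nonzero submodule of
$\tilde M$ meets $1\otimes M'$ nontrivially. The map $\tilde M\to M$ is
injective on $1\otimes M'$, so it is an isomorphism.
\end{proof}

\section{Complement}

\subsection{}
Under the hypotheses of \cite{P1}, Premet \cite{P2} shows that $U_\chi(\Lg)$ is
a matrix algebra over a smaller algebra. This persists in the situations of
Theorems A, B and C.

\begin{coro}
If $\KW$ holds for $\chi$, then $U_\chi(\Lg)\cong\Mat_{p^{r(\chi)}}(W_\chi)$
for an algebra $W_\chi$ of dimension $p^{\dim\Lg_\chi}$.
\end{coro}
\begin{proof}
By the Wedderburn--Malcev theorem, $U_\chi(\Lg)$ has a unital subalgebra
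isomorphic to the product of the $\End(M)$, where $M$ runs over the simple
modules. By $\KW$, this product has a unital subalgebra
$\Mat_{p^{r(\chi)}}(\tk)$. Let $W_\chi$ be its centralizer in $U_\chi(\Lg)$.
\end{proof}

\subsection{}\label{ss-orbit}
The exponent $r(\chi)$ cannot be replaced by $\frac12\dim G.\chi$. Let $p=2$,
$G=Sp(V)$ and $\dim V=2n$. Let $\eta\neq0$ vanish on $\Lo(V)$. By Lemma
\ref{ss-twist}, $\eta$ is the $p$-character of a one dimensional module. But
$\Lsp(V)/\Lo(V)$ is the Frobenius twist of $V$, so $\dim G.\eta=2n$.

\subsection{}\label{ss-ss}
Semisimple characters which are not of Levi type can be treated directly, in
all types.

\begin{prop}
Let $G$ and $p$ be arbitrary. If $\chi$ vanishes on all root spaces, then $\KW$
holds for $\chi$.
\end{prop}
\begin{proof}
Let $\Psi$ be the set of positive roots $\alpha$ with $\chi(h_\alpha)\neq0$.
Then $r(\chi)=|\Psi|$.

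Let $M$ be a simple $U_\chi(\Lg)$-module. The torus $T$ fixes $\chi$, so it
acts on $U_\chi(\Lg)$. Being connected, it preserves the annihilator of $M$.
The resulting homomorphism $T\to PGL(M)$ lifts to $GL(M)$. So $M$ has a grading
by the character group $X(T)$ in which $e_\alpha$ has degree $\alpha$.

Let $\alpha\in\Psi$. On $M$ we have
$h_\alpha^p-h_\alpha=\chi(h_\alpha)^p\neq0$. Hence $h_\alpha$ is
diagonalizable, with no eigenvalue in $\mathbb F_p$. If $e_\alpha m=0$ and
$h_\alpha m=\mu m$, then
$$e_\alpha^{p-1}e_{-\alpha}^{p-1}m=\prod_{j=1}^{p-1}j(\mu-j+1)\cdot m,$$
and the scalar is nonzero. Thus $\ker e_\alpha\subset\operatorname{Im}
e_\alpha^{p-1}$. As $e_\alpha^p=0$, all Jordan blocks of $e_\alpha$ have size
$p$.

It follows that the graded character of $M$ is divisible by
$1+\mathrm e^\alpha+\cdots+\mathrm e^{(p-1)\alpha}$ in the factorial ring
$\mathbb Z[X(T)]$. Distinct positive roots are not proportional, so these
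elements are pairwise coprime. Their product over $\Psi$ therefore divides the
character. Evaluating at $1\in T$ shows that $p^{|\Psi|}$ divides $\dim M$.
\end{proof}

\subsection{}\label{ss-left}
We have not proved $\KW$ for every $\chi$ and every $G$. Let $p$ be bad, and
let $G$ be exceptional or an isogeny form of a classical group other than $Sp$
and $SO$. Theorem A and Proposition \ref{ss-ss} leave out those $\chi$ which
are neither of Levi type nor conjugate to a form vanishing on all root spaces.
For such $\chi$, Theorem C gives $\KW$ for all but finitely many scalar
multiples of $\chi$. We do not know whether exceptional multiples occur.

\end{document}
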